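\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cI}{\mathcal I}
\newcommand{\cA}{\mathcal A}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\cond}{cond}

\begin{document}

\title[Local uniqueness of excited states without symmetry]{Local uniqueness without symmetry for almost all excited states of $-\Delta u+u-u^3=0$ in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $k$-th excited state $u_k$ of $-\Delta u+u-u^3=0$ in $\R^3$ is known to be unique among radial solutions with $k$ zeros. We remove the radial assumption, locally, for almost every $k$. For all but $O(K^{1-\delta})$ indices $k\le K$, the kernel of the linearized operator in $L^2(\R^3)$ is generated by translations, and the only solutions near $u_k$ in $H^1(\R^3)$ are its translates. We view the radial equation as a damped oscillator and show that a degenerate state forces an integer point to lie extremely close to an analytic surface. The passage over the saddle of the potential adds a logarithm to the equation of this surface, and this makes such points rare.
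\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study real solutions of
\begin{equation}\label{pde}
-\Delta u+u-u^3=0,\qquad u\in H^1(\R^3).
\end{equation}
Up to sign, the nonzero radial ones are the solutions of
\begin{equation}\label{ode}
u''+\frac2r u'+u^3-u=0,\qquad u(0)=b>0,\quad u'(0)=0,
\end{equation}
that tend to zero. Such a solution is a \emph{ground state} if it is positive, and a \emph{$k$-th excited state} if it has exactly $k\ge1$ zeros. These states exist for every $k$ \cite{Ry,MTW}; see \cite{BL} for general nonlinearities. Coffman \cite{Co} proved that the ground state is unique, and Kwong \cite{Kw} treated all subcritical powers. Cohen, Li and Schlag \cite{CLS} gave a computer-assisted proof that the first twenty excited states are unique. Tang \cite{Ta} then settled the radial problem for all subcritical powers in dimensions at least three. In our case his theorem says that for each $k$ exactly one height $b=b_k$ gives a state $u_k$ with $k$ zeros, and that $b_k\uparrow\infty$. The planar case and more general nonlinearities are treated in \cite{ZZ,YZ}.

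These theorems compare $u_k$ with radial solutions only. Without symmetry \eqref{pde} has many further solutions \cite{MPW}, and the natural question is whether $u_k$ is isolated modulo translations. This is governed by
\[
H_k=-\Delta+1-3u_k^2\quad\text{on }L^2(\R^3).
\]
We call $u_k$ \emph{nondegenerate} if $\ker H_k$ is spanned by $\partial_1u_k,\partial_2u_k,\partial_3u_k$. For the ground state, the sectors of angular momentum $\ell\ge2$ are positive and cause no difficulty. For excited states they are not positive. Ao, Wei and Yao \cite{AWY} obtained nondegeneracy when the exponent is sufficiently close to the critical one, depending on $k$. Ao, Musso and Wei \cite{AMW} proved it for a family of nonradial solutions. We know of no earlier proof that any radial excited state of \eqref{pde} is nondegenerate in the full space.

\begin{theorem}\label{main}
There are $\delta>0$ and $C$ such that, for every $K\ge1$, all but at most $CK^{1-\delta}$ of the states $u_k$ with $k\le K$ have the following properties.
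\begin{enumerate}
\item[(i)] $u_k$ is nondegenerate.
\item[(ii)] There is $\eps_k>0$ such that every solution $v$ of \eqref{pde}, radial or not, with $\|v-u_k\|_{H^1}<\eps_k$ is a translate of $u_k$.
\end{enumerate}
\end{theorem}

One would like this for every $k$, and we do not prove that. The proof does not certify any individual index, and we have not computed $\delta$. The obstacle appears to be arithmetic. In Section~\ref{largest} some of the numbers that must avoid the integers take the form $\alpha k-\alpha'\log k+\mathrm{const}+o(1)$, and we know of no mechanism that prevents an exact coincidence. No computer calculation is used.

\section{Overview of approach}

\subsection{Toy example: integer points on a cone}
Suppose we want few $k\in[K,2K]$ to occur in integer points of a surface $k=f(j,\ell)$. If $f$ is homogeneous of degree one, a single integer point produces a ray of them, and a positive proportion of the $k$ occur. A perturbation of $f$ that is algebraic along rays might still leave many points. A term $(\log\ell)/\ell$ does not, because algebraic functions of bounded degree cannot approximate a logarithm arbitrarily well.

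\subsection{Finding and isolating degenerate states}
Section~\ref{dyn} describes $u_k$ by an adiabatic invariant $R^2$. It expresses $k$ as a function $\cK(R)$, up to any prescribed power of $1/K$, and finds a term $(\log R)/R$ in $\cK$. Section~\ref{var} shows that a kernel in the sector $\ell$ forces a second function of $(R,\ell)$ to be almost exactly an integer $j$. Three extreme ranges of $\ell$ are handled there separately. Section~\ref{proof} counts the integer points $(k,j,\ell)$.

Several classical ideas enter. We embed a map close to the identity in a flow, as in Neishtadt \cite{N1}. Separatrix crossings were analysed in \cite{CET,N2}. We use Hermite's product of Lam\'e solutions \cite[Chapter 23]{WW}, and our quantization rule is that of a Wannier--Stark ladder \cite{Wa}. The counting uses the determinant method of Bombieri and Pila \cite{BP} and Jarn\'{\i}k's convexity argument \cite{Ja}. It is close in spirit to \cite{PW,Ha}.

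\subsection{Conventions}
Throughout, $K$ is large and $K\le k\le2K$. We choose a large $\ell_0$, then a small $\sigma>0$, then a large $N$, and finally $K$. The exponent $C$ in $K^{C\sigma}$ does not depend on $\sigma$ or $N$. Formal series are truncated at an order $N'$ large enough that the errors written $O(K^{-N})$ hold. We put $n_0=\lfloor K^\sigma\rfloor$ and $n_1=\lfloor K^{1/100}\rfloor$. Three elementary facts are used repeatedly.
\begin{enumerate}
\item[(F1)] A function that is holomorphic and $O(K^C)$ in $K^{-\delta}<|\tau|<K^\delta$ is, for $|\tau|\asymp1$, within $K^{-N}$ of a Laurent polynomial of degree $O((N+C)/\delta)$.
\item[(F2)] Let $f$ be holomorphic and $O(1)$ on a fixed neighbourhood of a compact interval $I$, with $\sup_I|f|=1$. Then $I\cap\{|f|\le\Delta\}$ is covered by $O(1)$ intervals of length $O(\Delta^c)$. Indeed, Jensen's formula bounds the number of zeros near $I$, and these can be factored out.
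\item[(F3)] Let $f$ be holomorphic and $O(K^C)$ in a disc of radius $cK^\sigma$ about a real $x$, and $O(\Delta)$ at the integers in it. Then $f(x)=O(\Delta+K^{-N})$, by Lagrange interpolation at boundedly many nodes.
\end{enumerate}

\section{Analytical description of the damped oscillator}\label{dyn}

\subsection{Basic properties}
Let $F(u)=u^4/4-u^2/2$. The energy $\cE=u'^2/2+F(u)$ satisfies $\cE'=-2u'^2/r$, so it is positive on a decaying solution. The zeros $\rho_n$ of $u_k$ therefore alternate with its critical points $c_n$, which we call \emph{peaks}:
\[
0=c_0<\rho_1<c_1<\dots<\rho_k<c_k,\qquad |u_k(c_n)|>\sqrt2 .
\]
Put $E_n=\cE(\rho_n)$.

Let $U$ solve $U''+U^3-U=0$ with $U(0)=0$ and energy $E>0$. Let $T(E)$ be the distance between its zeros, and put $J=\int_0^TU'^2$ and $M_i=\int_0^TU^{2i}$. The standard identities for these complete elliptic integrals are
\begin{equation}\label{PF}
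\begin{gathered}
J'=T,\qquad 4E(1+4E)T'=-3J,\\
M_1=3J-4ET,\qquad M_2=4J-4ET,\qquad 5M_3=12EM_1+8M_2 .
\end{gathered}
\end{equation}
We use the notation
\[
\eta=\log E,\quad z=E^{-1/2},\quad q=\sqrt{1+4E},\quad \omega=\frac{ET}{J},\quad s(E)=\int_E^\infty\frac{dE'}{2J(E')^{3/2}},\quad a=s(0).
\]
Holomorphy in $E$ refers to a strip $|\operatorname{Im}\eta|<c$. \emph{Analytic at infinity} means holomorphic in $z$ near $0$. By scaling, $E^{-3/4}J$ is analytic at infinity. As $E\to0$ we have
\[
J=\tfrac43+E\log(1/E)+\mathrm{const}\cdot E+O(E^2\log E),
\]
and this may be differentiated. So $\omega\asymp1$ for $E\ge1$, and $\omega\asymp E\log(2/E)$ for $E\le1$.

\subsection{From one zero to the next}
Near a zero $\rho$ put $\eps=1/\rho$ and $t=r-\rho$. The friction coefficient is then $2\eps/(1+\eps t)$.

\begin{lemma}\label{half}
Start from a zero with energy $E$. The time $\hat t$ to the next peak and the energy $\hat E$ there are holomorphic in $(\eps,E)$ for $|\eps T|<c$, and
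\[
\hat t=T/2+O(\eps T^2),\qquad \hat E=E-\eps J+O(\eps^2TJ).
\]
\end{lemma}

\begin{proof}
For $|E|\ge1$, rescale $u$ by $E^{1/4}$ and $t$ by $E^{-1/4}$. The problem then depends regularly on $\eps E^{-1/4}$ and $z$. For $|E|\le1$, use $u\in[0,1]$ as the independent variable:
\[
\frac{dt}{du}=(2\cE-2F)^{-1/2},\qquad \frac{d\cE}{du}=-\frac{2\eps}{1+\eps t}(2\cE-2F)^{1/2}.
\]
Since $|E-F|\asymp|E|+u^2$, Picard iteration gives $\cE-F=(E-F)(1+O(\eps))$ and $t=O(T)$. The arc from $u=1$ to the peak is a regular problem on a bounded interval. In both cases $\hat t=O(T)$ and $\hat E-E=O(\eps J)$. At $\eps=0$ we have $\hat t=T/2$ and $\partial_\eps\hat E=-J$. Cauchy's estimates give the rest.
\end{proof}

Put $\Pi(\eps,E)=(\eps/(1+\eps\hat t),\hat E)$ and $S(\eps,E)=(-\eps,E)$. The map to the preceding peak is $S\Pi S$. So the map from one zero to the next is $\cP=S\Pi^{-1}S\Pi$, and $S\cP S=\cP^{-1}$. Its natural small parameter is
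\[
h=\frac{J(E)}{\rho E},\qquad\text{with}\quad h\omega=\eps T .
\]
By Lemma~\ref{half}, $\cP$ is holomorphic for $|h|<c$, uniformly in $\eta$, and analytic at infinity in the coordinates $(h,z)$. It changes $\eta$ by $-2h+O(h^2)$ and $\log\rho$ by $h\omega(1+O(h))$.

The operator $\cP^*-1$ raises the order in $h$, so $\log\cP^*$ is a formal vector field. Reversibility makes it odd under $S$. Let $X$ be its truncation in the coordinates $(\log\rho,\eta)$. Then $X\eta$ and $X\log\rho$ are odd in $h$, and
\[
X\eta=-2h(1+O(h^2)),\qquad X\log\rho=h\omega(1+O(h^2)).
\]
The time-one map of $X$ agrees with $\cP$ up to $O(h^{N'})$.

We label the trajectories of $X$ by the value $R$ of $\rho\sqrt J$ at $E=1$, and we write $x$ for time along them. Integration in $\eta$ gives
\begin{equation}\label{traj}
\rho(R,E)=\frac{R}{\sqrt J}\,(1+O(h^2\omega)),\qquad
\frac{dx}{d\eta}=R\,\partial_\eta s+O(h),\qquad
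|h|\asymp\frac{|E|^{1/8}+|E|^{-1}}{|R|}.
\end{equation}
This holds for complex $R$ of any argument, as long as $h$ is small. In particular $\rho/R$ is holomorphic in $1/R$ near $0$.

Suppose $R\asymp K$ and $h\lesssim K^{-\sigma}$. Each step has Lipschitz constant $1+O(h)$, and $\sum h=O(\log K)$. So errors grow at most polynomially in $K$, and an orbit of $\cP$ stays within $K^{-N}$ of the trajectory through any of its points.

\subsection{The equation at infinite height}
The function $w(r)=u(r/b)/b$ solves
\[
w''+\frac2rw'+w^3-\beta w=0,\qquad w(0)=1,\qquad \beta=b^{-2}.
\]
The values $h_n,z_n$ of $h,z$ at the $n$-th zero are functions of $\beta$.

\begin{lemma}\label{inner}
There is $n_*$ such that, for $n\ge n_*$, the functions $nh_n$ and $z_n/(\beta n^4)$ are holomorphic and of modulus $\asymp1$ for $|\beta|\le cn^{-4}$. As $n\to\infty$ they converge, uniformly as functions of $\beta n^4$, to the functions defined by
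\[
n=Rs(E),\qquad h=J^{3/2}/(RE),\qquad R^{-4}=\mathrm{const}\cdot\beta .
\]
\end{lemma}

\begin{proof}
For $\beta=0$ we have the subcritical Lane--Emden equation, whose solution has infinitely many zeros (see \cite{MTW}). In the variable $\log r$, the function $v=rw$ solves $\ddot v-\dot v+v^3=0$. Its energy $\dot v^2/2+v^4/4$ increases, and it is unbounded by LaSalle's principle. At a zero $|\dot v|\asymp h^{-2}$. Hence $h_n$ is small from some $n_*$ on.

The map $\cP$ has the form
\[
h_{n+1}^{-1}=h_n^{-1}+g(h_n,z_n),\qquad \log z_{n+1}=\log z_n+h_n+O(h_n^2),
\]
with $g$ holomorphic and $g(0,0)=1/4$. Induction gives
\[
h_n^{-1}=n/4+O(\log n+n|z_n|),\qquad z_n=\zeta\beta n^4(1+o(1)+O(z_n))
\]
for a constant $\zeta>0$. Every scaling limit therefore solves $(h^{-1})'=g(0,z)$, $(\log z)'=h$, with $h^{-1}=n/4+O(n^5)$ and $z=\zeta\beta n^4(1+O(n^4))$ as $n\to0$. These conditions determine the solution, and the stated functions satisfy them.
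\end{proof}

\subsection{Passing over the saddle}
Consider a solution that decays at infinity and has its last peak at $r\asymp K$. Number its zeros $\rho^{(m)}$, their energies $E^{(m)}$ and its peaks $c^{(m)}$ from the outside, so that $c^{(1)}>\rho^{(1)}>c^{(2)}>\cdots$.

\begin{lemma}\label{outer}
Let $m\le n\le n_1$ and $(\rho,E)=(\rho^{(n)},E^{(n)})$. Then
\begin{equation}\label{ladder}
E^{(m)}=\frac{8m}{3\rho}(1+O(K^{-3/4})),
\end{equation}
and $\rho^{(m)}$ is at distance $\frac12T(E^{(m)})+O(K^{-3/4})$ from both adjacent peaks. These data extend holomorphically, with the same estimates, to a complex $cK$-neighbourhood of $c^{(1)}$. For real data,
\begin{equation}\label{anomaly}
n=A(\rho,E)+\frac{\log\rho}{12\rho}+O(K^{-1}n^{-2}+K^{-3/2}),
\end{equation}
where $A$ is a combination of $\rho,1,\rho^{-1}$ with coefficients holomorphic in $E$ and $O(\log K)$.
\end{lemma}

\begin{proof}
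Let $Q=\sqrt2\sech t$ and $\eps=1/c^{(1)}$. The operator $-\partial_t^2+1-3Q^2$ is invertible on the half line with the Neumann condition. The friction term has norm $O(\eps)$, also for complex $\eps$ near the positive axis. The implicit function theorem in $H^2(0,\infty)$ gives a unique decaying solution near $Q$ with a peak at $t=0$. It is holomorphic in $\eps$, and its peak energy is $4\eps/3+O(\eps^2)$.

Now apply $\Pi^{-1}$ and $S\Pi S$ alternately. By Lemma~\ref{half}, each half step takes time $T/2+O(\eps T^2)$ and adds energy $\eps J+O(\eps^2T)$. This proves the first assertions. It also shows that the energy at $c^{(m)}$ is $\hat E=(8m-4)/(3c^{(m)})+O(K^{-7/4})$.

On the nodal interval around a peak $c^{(m)}$, put $t=r-c^{(m)}$ and $\eps=1/c^{(m)}$. Positivity of the energy and the estimates just obtained give $|u|+|u'|\lesssim e^{-|t|}$. The propagator of the linearization at $Q$ is $O(e^{|t-t'|})$. Two applications of Gronwall's inequality give, in $C^1$,
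\begin{equation}\label{bump}
|u|=Q+\hat EU_1+\eps U_2+O\big((\hat E+\eps)^2(1+|t|)e^{|t|}\big),
\end{equation}
with fixed functions $U_i=O(e^{|t|})$. Since $\int Q^4=16/3$, we have on this interval
\[
\tfrac12\int ru^4\,dr=\tfrac83c^{(m)}+a_1m+a_2+O(K^{-3/4})
\]
with absolute constants $a_1,a_2$.

The function $\frac12((ru)')^2-\frac12r^2u^2+\frac14r^2u^4$ has derivative $-ru^4/2$ and equals $\rho^2E$ at a zero. Hence
\begin{equation}\label{Hid}
\rho^2E=\tfrac12\int_\rho^\infty ru^4\,dr=\tfrac83(n\rho+\Sigma_n)+P_2(n)+O(K^{-1/2}),
\end{equation}
where $P_2$ is a fixed quadratic polynomial and, with $T_m=T(E^{(m)})$,
\[
\Sigma_n=\sum_{m<n}mT_m+\tfrac n2T_n .
\]
By \eqref{ladder}, $T_m=T(E)+\log(n/m)+O(K^{-3/4})$. The Euler--Maclaurin formula for $\sum m\log m$ now gives
\begin{equation}\label{Sigma}
\Sigma_n=\frac{n^2}2T(E)+\frac{n^2}4-\frac1{12}\log n+\mathrm{const}+O(n^{-2}+K^{-1/2}).
\end{equation}
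Solve \eqref{Hid} for the term $n\rho$, and substitute $n=\frac38\rho E(1+O(K^{-3/4}))$ in all other terms. This gives \eqref{anomaly}.
\end{proof}

\subsection{Counting the zeros}
Put
\[
\cI=[K/(2a),3K/a],\qquad \cA=\{K^{1-\sigma/2}<|R|<K^{1+\sigma/2}\}.
\]
A superscript $\flat$ will mark functions that are single valued and holomorphic for $R$ in the annulus $\cA$.

\begin{proposition}\label{index}
There are a time function $x(R,E)$ on the trajectories and a function $\cK(R)=O(K)$, holomorphic for $R$ within $cK$ of $\cI$ and $K^{\sigma-1}\lesssim|E|\lesssim K^{8-8\sigma}$, with the following properties.
\begin{enumerate}
\item[(a)] Each $u_k$ has a parameter $R_k\in\cI$ such that its $n$-th zero, for $n_0\le n\le k-n_0$, lies within $K^{-N}$ of the point $x=n$ of the trajectory $R_k$. Moreover
\[
k=\cK(R_k)+O(K^{-N})=aR_k+\theta+O(K^{-1/100}),
\]
where $\theta=O(K^\sigma)$ does not depend on $k$.
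\item[(b)] $x=x^\flat+O(K^{-3})$, where $x^\flat(R,E)=Rs(E)+O(K^\sigma)$ on $\cA$.
\item[(c)] For $R\in\cI$, and with $\cK^\flat=O(K^2)$ on $\cA$,
\[
\cK(R)=\cK^\flat(R)+\frac{\log R}{6\sqrt3\,R}+O(K^{-1-2\sigma}).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Take $\beta\asymp K^{-4}$ and the trajectory through the $n_0$-th zero. By Lemma~\ref{inner} and \eqref{traj}, its parameter is $R=\mathrm{const}\cdot\beta^{-1/4}(1+o(1))$, holomorphically in $\beta$. So $\beta$ is a holomorphic function of $R$. Normalize $x$ to equal $n_0$ at that zero.

Follow the solution until $E\asymp K^{\sigma-1}$. By the first equality in \eqref{Hid}, each later nodal interval of a decaying solution contributes at least $c\rho$ to $\rho^2E$. So only $O(n_0)$ zeros remain, each with $E\gtrsim1/\rho$, and Lemmas~\ref{half} and~\ref{outer} apply to them. Running this argument first with $\sqrt{b_k}$ in place of $K$ shows that $k\asymp\sqrt{b_k}$. Thus it applies to $u_k$.

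At $z=0$ we have $Xh=-h^2(\frac14+O(h^2))$, an even function of $h$. So $1/Xh$ has a primitive $\mathfrak X(h)=4/h+O(h)$ with no logarithm. For $x\lesssim n_1$ we have $z=O(K^{-4+1/25})$, and Lemma~\ref{inner} gives
\[
x=\mathfrak X(h)+\theta_1+O(K^{-3}),
\]
with $\theta_1=O(K^\sigma)$ independent of $R$. Define $x^\flat=\mathfrak X(h)+\theta_1$ at $E=K^{8-8\sigma}$, and continue it along trajectories. Then (b) follows from \eqref{traj}. Starting instead from $x\asymp n_1$ gives, for $x\ge n_1$,
\begin{equation}\label{xsharp}
x=Rs(E)+\theta_1+O(h+K^{-1/100}).
\end{equation}

By Lemma~\ref{outer}, the zero $\rho^{(n_0)}$ of a decaying solution lies on a trajectory with $R=\frac2{\sqrt3}c^{(1)}(1+o(1))$. This relation is holomorphic, and hence invertible. Define $\cK(R)$ as the value of $x$ at that zero, plus $n_0-1$. Then $k=\cK(R_k)+O(K^{-N})$. At $\rho^{(n_1)}$ we have $R(a-s(E))=n_1+O(K^{-1/2})$ by \eqref{ladder}. So \eqref{xsharp} completes (a).

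Finally, put $n=\cK(R)+1-x$ along the trajectory $R\in\cI$. Formula \eqref{anomaly} holds when $n\asymp n_0$ is an integer. By (F3) it holds in between, and in particular at the fixed energy $E=K^{\sigma-1}$. There $\rho(R,E)=\frac{\sqrt3}2R(1+O(K^{-1/2}))$, and both $A(\rho(R,E),E)$ and $x^\flat(R,E)$ are holomorphic in $\cA$. This proves (c).
\end{proof}

\section{The equation of variation}\label{var}

Separation of variables reduces the kernel of $H_k$ to the equations
\begin{equation}\label{lin}
-\varphi''+V\varphi=0,\qquad V=1+\frac{\nu}{r^2}-3u_k^2,\qquad \nu=\ell(\ell+1).
\end{equation}
We call $(k,\ell)$ \emph{singular} if the solution with $\varphi\sim r^{\ell+1}$ at $0$ decays at infinity. For $\ell=1$ that solution is a multiple of $ru_k'$, which accounts for the translations. So $u_k$ is degenerate exactly when $(k,\ell)$ is singular for some $\ell\ne1$. Put $\mu=\nu-2$.

\subsection{The Lam\'e band}
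For $\lambda>0$ consider $\varphi''=(1+\lambda-3U^2)\varphi$ between two consecutive peaks of $U$. At $\lambda=0$ the solution $U'$ has one sign and vanishes at both ends. So the Dirichlet problem is coercive for $\lambda>0$. The energy $\int\varphi'^2+(1+\lambda-3U^2)\varphi^2$ of a solution is a quadratic form $B(E,\lambda)$ in its two boundary values.

The eigenvalues $B_\pm$ of $B$ belong to the vectors $(1,\pm1)$. When $\lambda/q$ lies in a compact subset of $(0,\infty)$, we have $\partial_\lambda B_\pm\asymp q^{-1/2}$. They vanish at
\[
\lambda_+=1+\sqrt{3q^2+1},\qquad \lambda_-=\tfrac32(1+q),
\]
where the solutions are $U^2+(\lambda-3)/3$ and $U\sqrt{U^2+2(\lambda-3)/3}$. As $E\to0$ we have $\lambda_\pm=3+3E+O(E^2)$.

The expression $(1+\cos\kappa)B_++(1-\cos\kappa)B_-$ vanishes at a unique $\lambda(E,\kappa)\in[\lambda_-,\lambda_+]$. At this value there is a Floquet solution with multiplier $e^{i\kappa}$. Put
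\[
\Lambda(E,\kappa)=\frac{\lambda(E,\kappa)}{J(E)},\qquad \Lambda(E)=\Lambda(E,\pi),\qquad m_\kappa(E)=\frac{s(E)}{\sqrt{\Lambda(E,\kappa)}}.
\]

\begin{lemma}\label{band}
Uniformly in $E>0$ and $\kappa$, we have $-\partial_\eta\log\Lambda(E,\kappa)\asymp\omega$ and $\partial_\eta\log m_\kappa\asymp\omega/q$.
\end{lemma}

\begin{proof}
Let $y=U^2$, $\alpha=\frac23(\lambda-3)$ and $\alpha_0=\frac23\lambda\alpha-4E$. From $y'^2=8Ey+4y^2-2y^3$ one checks that $P=y^2+\alpha y+\alpha_0$ solves the third order equation for products of solutions. So the Floquet solution can be normalized by $|\varphi|^2=P$; the band edges follow by continuity. Then
\[
|\varphi'|^2-(1+\lambda-3y)|\varphi|^2=y^3+\tfrac32\alpha y^2+3\alpha_0y+2E\alpha-2(1+\lambda)\alpha_0,
\]
and the $y$-derivative of the right side is $3P$. The Hellmann--Feynman formula, including the variation of the period, therefore reads
\[
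\partial_E\lambda\int_0^TP=M_3'+\tfrac32\alpha M_2'+3\alpha_0M_1'+(2E\alpha-2(1+\lambda)\alpha_0)T'.
\]
Put $\bar y=M_1/T$ and $\vartheta=(\lambda+1)(\lambda-3)/(12E)\in(0,1]$. Inserting \eqref{PF} gives
\begin{equation}\label{HF}
\frac{q\,\partial_q\lambda}{\lambda}=1-\frac{(3-2\vartheta)\bar y+(\lambda-3)/3}{(\lambda-1)\bar y+4E(2\vartheta-1)-2(\lambda-3)/3}.
\end{equation}
The denominator is $\frac3{2T}\int P>0$. Since $2\vartheta-1\le\vartheta$, it is at most $(\lambda-1)(\bar y+(\lambda-3)/3)$. Thus \eqref{HF} is at most $1-(3q^2+1)^{-1/2}$. With $\lambda_0=q+\frac12$, this yields
\begin{equation}\label{l0}
q\,\partial_q\log(\lambda_0/\lambda)\ge(3q^2+1)^{-1/2}-(2q+1)^{-1}\gtrsim1/q .
\end{equation}

Next we show that $s/\sqrt{\lambda_0/J}$ increases with $q$. Its numerator and denominator both vanish at infinity. So it suffices to show that
\[
\Theta=\frac{\partial_q\sqrt{\lambda_0/J}}{\partial_qs}=\lambda_0^{1/2}T-\frac{2J}{q\lambda_0^{1/2}}
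\]
decreases. By \eqref{PF},
\[
\frac{2\lambda_0^{1/2}q^2}{J}\,\partial_q\Theta=-\frac{q^2T}J+4+\frac{2q}{\lambda_0}-\frac{3q\lambda_0}{q^2-1}<-\frac{q^2T}J+3-\frac{13}{6q}.
\]
The inequality $M_1^2\le TM_2$ says that $3\bar y^2\le4\bar y+q^2-1$, so $\bar y\le1+q/\sqrt3$. Hence $3J/T=\bar y+q^2-1\le q^2+q/\sqrt3$, and $q^2T/J\ge3-\sqrt3/q$. Therefore $\partial_q\Theta<0$.

Together with \eqref{l0}, this shows that $\partial_\eta\log m_\kappa$ is positive, and is $\gtrsim1/q$ for $E\ge1$. It is $O(1/q)$ there because $m_\kappa$ is analytic at infinity. For small $E$ the denominator in \eqref{HF} is $\gtrsim M_2/T\gtrsim\bar y+E$. So $\partial_E\lambda=O(1)$ and $\partial_\eta\log m_\kappa=\omega/2+O(E)$. This proves the second claim. The first follows from $\Lambda=s^2/m_\kappa^2$.
\end{proof}

Define $E_\kappa$ by $\Lambda(E_\kappa,\kappa)=\Lambda(E)$. Then $E_\kappa\asymp E$, and $E_\kappa=E+O(E^2)$ for small $E$. Put
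\begin{equation}\label{sbar}
\bar s(E)=\frac1{2\pi}\int_0^{2\pi}s(E_\kappa)\,d\kappa,\qquad m(E)=\frac{\bar s(E)}{\sqrt{\Lambda(E)}}.
\end{equation}
Since $m$ is the mean of $m_\kappa(E_\kappa)$, Lemma~\ref{band} gives $\partial_\eta m\asymp\omega/q$.

\subsection{A quantization rule}
Let $\ell\ge2$. Comparison with $ru_k'$ shows that on $I_n=[c_{n-1},c_n]$, with Dirichlet conditions,
\[
\int\varphi'^2+V\varphi^2\ge\mu\int\varphi^2/r^2 .
\]
This includes $I_{k+1}=[c_k,\infty)$. Let $B_n$ be the energy on $I_n$ of the solution with $\varphi(c_i)=\sqrt{c_i}\,y_i$ at the finite endpoints. This normalization makes $B_n$ invariant under rescaling of $r$. The form $\sum B_n$ is given by a tridiagonal $k\times k$ matrix $\cJ$, and $(k,\ell)$ is singular exactly when $\cJ$ is.

For $n_*\le n\le k$, and $\lambda/q$ in a compact subset of $(0,\infty)$,
\begin{equation}\label{Bn}
B_n=\rho_n\big(B(E_n,\lambda)+O(q^{1/2}h\omega)\big),\qquad\lambda=\nu/\rho_n^2 .
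\end{equation}
To see this, parametrize $I_n$ as in the proof of Lemma~\ref{half}, allowing complex data. The coefficients of the energy form are then uniformly close to those of a real frozen problem, which is uniformly coercive. By the Lax--Milgram lemma, $B_n/(\rho_nq^{1/2})$ is bounded and holomorphic in $(\eps,\eta,\lambda/q)$ for $|\eps T|<c$. Cauchy's estimate in $\eps$ gives \eqref{Bn}.

By \eqref{Bn} and monotonicity in $\nu$, the form $B_n$ is positive definite if $\lambda\ge\lambda_+(1+Ch\omega)$. It is negative definite if $\lambda\le\lambda_-(1-Ch\omega)$.

For the rest of this subsection assume that
\begin{equation}\label{Estar}
\ell\ge\ell_0,\qquad \ell=R_k\sqrt{\Lambda(E_*)},\qquad E_*\ge K^{2\sigma-1}.
\end{equation}
Put $\omega_*=\omega(E_*)$ and $\hbar=J(E_*)^{3/2}/(R_kE_*)$. Then $1/\ell\lesssim\hbar\omega_*$, and $\hbar\asymp1/\ell$ if $E_*\ge1$. For a large constant $C_0$, the \emph{window} is the set of $n$ with $|\log(E_n/E_*)|\le3C_0$. It contains $\asymp1/\hbar$ indices.

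\begin{lemma}\label{local}
The form $B_n$ is positive definite if $E_n\ge e^{C_0}E_*$. It is negative definite if $E_n\le e^{-C_0}E_*$ or $n=k+1$. If $\cJ y=0$ and $y$ has norm one on the window, then $y_n=O(e^{-c/\hbar})$ for $2C_0\le|\log(E_n/E_*)|\le3C_0$.
\end{lemma}

\begin{proof}
For $n_*\le n\le k-n_0$ we have $\rho_n^2J(E_n)=R_k^2(1+O(h_n^2\omega))$. For $n\ge n_0$ this is \eqref{traj}. For $n<n_0$ it follows by summing the changes $O(h^3)$ in single steps. Hence
\[
\frac{\nu}{\rho_n^2\lambda(E_n,\kappa)}=\frac{\Lambda(E_*)}{\Lambda(E_n,\kappa)}\big(1+O(1/\ell+h_n^2\omega)\big).
\]
By Lemma~\ref{band}, the logarithm of the first factor is at least $c\,\omega(E_n)$ in the first case, and at most $-c\,\omega_*$ in the second. This dominates all the errors.

For $n<n_*$ the function $r^2u_k^2$ is bounded on $I_n$, so $V>0$. For $n>k-n_0$ we have $\nu/\rho_n^2\le3-c\omega_*$, while $\lambda_-\ge3$ and $h\omega\lesssim K^{-1}\log K\ll\omega_*$. On $I_{k+1}$ use the trial function $\sech^2t$.

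For a null vector put
\[
S_n=\varphi\varphi'(c_n)=\sum_{i\le n}B_i(y)=-\sum_{i>n}B_i(y).
\]
This is nonnegative in both definite regions. The terms $\varphi\varphi'$ at the ends of $I_n$ are bounded by $|y||B_ny|$, where now $y=(y_{n-1},y_n)$. So for definite $B_n$, with condition number $\cond B_n$,
\begin{equation}\label{agmon}
|S_{n-1}|,\ |S_n|\le(\cond B_n)^{1/2}|B_n(y)|=(\cond B_n)^{1/2}|S_n-S_{n-1}|.
\end{equation}
In the definite parts of the window, both eigenvalues of $B_n$ have size $\asymp\ell\omega_*$. So $S_n$, and with it $|y_n|^2$, decays geometrically towards both ends.
\end{proof}

Identify a sequence $v$ with $\hat v=\sum v_ne^{in\kappa}$, so that $n$ becomes $D=-i\partial_\kappa$. Interpolate the zeros in the window by a trajectory, with an error $O(\hbar^{N'})$. We use the trajectory $R_k$ if $\ell\ge K^{0.81}$. Otherwise we use the one through a zero in the window, and redefine $E_*$ accordingly. Let $x_*$ be the index at which the trajectory reaches $E_*$, and put $\xi=\hbar(n-x_*)$. On the window, $\cJ/(\ell\omega_*)$ has the symbol
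\[
p(\xi,\kappa)=\frac{\cJ_{n,n}+\cJ_{n+1,n}e^{i\kappa}+\cJ_{n-1,n}e^{-i\kappa}}{\ell\omega_*}.
\]
By \eqref{traj} we have $\lambda=\Lambda(E_*)J(E)(1+O(\hbar\omega_*))$, so $\lambda-\lambda_\pm=O(q\omega_*)$. By \eqref{Bn}, $p$ is therefore uniformly bounded and holomorphic in $(\xi,\kappa,\hbar,\eta_*)$, for complex $\hbar$ near $0$.

At $\hbar=0$ the symbol is a factor of size $\asymp1$ times
\[
\frac{\Lambda(E_*)-\Lambda(E,\kappa)}{\Lambda(E_*)\,\omega_*},\qquad\text{where}\quad \xi=\hbar R\,(s(E)-s(E_*)).
\]
Note that $\hbar R$ depends only on $E_*$. By Lemma~\ref{band}, this leading symbol equals $f_0(\xi,\kappa)(\xi-\Xi_0(\kappa))$, where $|f_0|\asymp1$ and $\Xi_0=\hbar R\,(s(E_{*,\kappa})-s(E_*))$.

We extend this factorization to all orders in the semiclassical calculus on the circle \cite{Zw}. We seek $f=\sum\hbar^if_i(\xi,\kappa)$ and $\Xi=\sum\hbar^i\Xi_i(\kappa)$ with $f\#(\xi-\Xi)=p+O(\hbar^{N'})$. At order $i$ the equation is
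\[
f_i\,(\xi-\Xi_0)-f_0\,\Xi_i=\text{known terms}.
\]
Evaluating at $\xi=\Xi_0$ determines $\Xi_i$, and division then determines $f_i$. All coefficients are bounded and holomorphic in $\eta_*$. Extend $f$ as an elliptic symbol outside the window. For $v$ supported in the window we obtain
\begin{equation}\label{factor}
\|(\hbar(D-x_*)-\Xi)\hat v\|\lesssim\frac{\|\cJ v\|}{\ell\omega_*}+\hbar^{N'}\|v\| .
\end{equation}
Let $\bar\Xi$ be the mean of $\Xi$. Since $\Xi_0$ is real, the periodic multiplier $\exp(\frac i\hbar\int_0^\kappa(\Xi-\bar\Xi))$ is bounded with bounded inverse. It conjugates the operator on the left of \eqref{factor} to $\hbar(D-x_*-\bar\Xi/\hbar)$.

\begin{proposition}\label{quant}
There is a holomorphic function
\[
j(R,E)=j^\flat(R,E)+O(K^{-3}),\qquad j^\flat=R\bar s(E)+O(K^\sigma)\ \text{ on }\cA,
\]
with the following property. If $(k,\ell)$ is singular, \eqref{Estar} holds and $\ell\ge K^{0.81}$, then $j(R_k,E_*)$ is within $O(K^{-N})$ of an integer.
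\end{proposition}

\begin{proof}
Take $j=x(R,E)+\operatorname{Re}\bar\Xi/\hbar$, with the real part extended holomorphically by reflection. Define $j^\flat$ in the same way from $x^\flat$. Apply \eqref{factor} to the null vector cut off to the window. Here $\hbar\lesssim K^{-2\sigma}$, so Lemma~\ref{local} makes the right side $O(\hbar K^{-N})$. The spectrum of $D$ is $\mathbb Z$, and the claim follows.
\end{proof}

\subsection{Bounded angular momentum}
For fixed $\ell$ there is no semiclassical parameter. Instead we show that the logarithm in \eqref{Sigma} reappears in the decaying solution, where the regular solution cannot match it.

\begin{lemma}\label{small}
Fix $\ell\ne1$ and take $\sigma$ small. Then $(k,\ell)$ is singular for at most $O(K^{1-\delta})$ values $k\in[K,2K]$, for some $\delta>0$.
\end{lemma}

\begin{proof}
\emph{One step.} Let $\psi=\varphi/r$, $g=\psi/u'$ and $G=r^2(u'\psi'-u''\psi)$. At a zero put $Y=(g,rg')$, so that $G=2\rho EY_2$. On a nodal interval let $\chi$ solve the equation for $\psi$ with $\nu=2$. Normalize it by $r^2(u'\chi'-u''\chi)=1$ and by $\chi'=0$ at the peak. Variation of constants gives
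\begin{equation}\label{voc}
\psi=\gamma u'+G\chi,\qquad \gamma'=-\mu\chi\psi,\qquad G'=\mu u'\psi .
\end{equation}

Let $|E|\le1$. We have $(\chi/u')'=(ru')^{-2}$, and $|u'|^2\asymp|E|+u^2$ for $|u|\le1$. Hence, also for complex data,
\[
\int|u'|^2\lesssim1,\qquad\int|u'\chi|\lesssim|\eps^2T|,\qquad\int|\chi|^2\lesssim|\eps^4/E| .
\]
At $\eps=0$, the function $\chi/\eps^2$ is $\partial_EU$ with time measured from the peak. By Cauchy's estimate,
\begin{equation}\label{ends}
\chi/u'=\pm\tfrac12\eps^2T'(E)(1+O(\eps T))
\end{equation}
at the left and the right end respectively, where $E$ is the energy at that end.

It follows that one step multiplies $Y$ by a holomorphic matrix $I+O(h)$. To first order, $G$ increases by $\mu Jg$ and $g$ increases by $-T'G/\rho^2$. For $|E|\ge1$ the same holds by scaling. The extended map is reversed by $S$, with $Y$ fixed. So we may include $Y$ in the construction of $X$, and we obtain
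\begin{equation}\label{Yflow}
\frac{dY}{d\eta}=\left[\begin{pmatrix}0&-\frac{3E}{4(1+4E)}\\[2pt]-\frac\mu4&\frac\omega2-1\end{pmatrix}+O(h^2)\right]Y .
\end{equation}
The matrix is even in $h$ and analytic at infinity. The eigenvalues of its leading part are $0,-1$ at $E=0$, and $(-5\pm\sqrt{12\nu+1})/16$ at $E=\infty$.

\emph{The decaying solution.} Use the notation of Lemma~\ref{outer}, with $n\asymp n_0$. Beyond $c^{(1)}+1$ we have $g'/g=O(r^{-2})$. Normalize $g=1$ at that point.

By \eqref{voc}, on the $m$-th nodal interval $\gamma$ equals a constant $\gamma_m$ up to $O(K^{-7/4})$; for $m=1$ we use this only up to $c^{(1)}+1$. Also $G(\rho^{(m)})=-\frac43\mu m(1+O(K^{-3/4}))$. By \eqref{ends} and \eqref{ladder}, both $g(\rho^{(m)})-\gamma_m$ and $\gamma_{m+1}-g(\rho^{(m)})$ equal $\mu/(4\rho)+O(K^{-7/4})$. Thus
\[
\frac{\gamma_m}{g(\rho)}=1-\frac{\mu(n-m+\frac12)}{2\rho}+O(K^{-3/2}),\qquad
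\frac{G(\rho)}{g(\rho)}=-\mu\Big(\int_\rho^\infty u'^2-\frac{\mu n^2}{3\rho}\Big)+O(K^{-5/4}).
\]
Next, $\int_\rho^\infty u'^2=\frac12\rho E+\frac12\int_\rho^\infty\cE$. On each nodal interval,
\[
\int\cE=[t\cE]+2\int tu'^2/r,
\]
and the last term is $O(K^{-7/4})$ by \eqref{bump}. Summing gives $\int_\rho^\infty\cE=E\Sigma_n/n+O(K^{-3/2})$. Therefore
\[
\frac{Y_2}{Y_1}=-\frac\mu4-\frac{\mu\Sigma_n}{4n\rho}+\frac{\mu^2n^2}{6\rho^2E}+O(K^{-5/4}).
\]
Inserting \eqref{Sigma} and \eqref{ladder}, we get
\begin{equation}\label{Zout}
\frac{Y_2}{Y_1}=A_1(\rho,E)+\frac{\mu\log\rho}{18\rho^2E}+O(K^{-1-3\sigma}).
\end{equation}
Here $A_1=O(1)$ is a Laurent polynomial in $\rho$ of bounded degree, with coefficients holomorphic in $E$. By (F3), this relation also holds on the interpolating trajectory at $E=K^{\sigma-1}$.

\emph{The regular solution.} Near $(h,z)=(0,0)$ we put \eqref{Yflow} and the equation for $h$ in Poincar\'e--Dulac normal form. The monomial $h^{2i}z^{i'}$ has weight $i'-i/2$ under $z\,d/dz$. The exponents $\theta_1,\theta_2$ of $Y$ differ by $\sqrt{12\nu+1}/4$. Since $12\nu+1$ is odd, this difference is not in $\frac12\mathbb Z$. So no off-diagonal term is resonant, and the only resonant monomials are the powers of $h^4z\asymp K^{-4}$.

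After polynomial changes $\tilde h=h(1+O(h^2+z))$ and $Y\mapsto\tilde Y$, we have
\[
z\frac{d\tilde h}{dz}=-\big(\tfrac14+O(h^4z)\big)\tilde h,\qquad
z\frac{d\tilde Y_i}{dz}=\big(\theta_i+O(h^4z)\big)\tilde Y_i ,
\]
up to remainders of order $N'$ in $(h,z)$. We use this from the $n_0$-th zero to the section $z=K^{-\sigma}$. On that section put $\tau=\mathrm{const}/\tilde h$, normalized so that $\tau=(R/K)(1+O(K^{-1}))$. By Lemma~\ref{inner}, both $\beta$ and $z_{n_0}$ equal constants times $\tau^{-4}(1+O(K^{-4+C\sigma}))$.

At the $n_0$-th zero, $\tilde Y$ is holomorphic for $|\beta|\le cn_0^{-4}$, and its norm lies between $n_0^{-C}$ and $n_0^C$. So it is a polynomial in $\beta$ of bounded degree, up to $O(K^{-N})$. Hence, on the section,
\[
\tilde Y=\mathbf b(\tau)+O(K^{-4+C\sigma}\|\mathbf b\|).
\]
Here the components of $\mathbf b$ are combinations of a fixed finite set of real powers of $\tau$, with coefficients depending on $K$. The norm is the supremum over the real range of $\tau$, and $\|\mathbf b\|\ge K^{-C}$.

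The transport by \eqref{Yflow} from this section to $E=K^{\sigma-1}$ is holomorphic and polynomially bounded for $|\tau|>K^{-\sigma/2}$. By the eigenvalues at $E=0$, it has norm $O(K^{1+C\sigma})$ for real $\tau$, and its inverse has norm $O(K^{C\sigma})$. By (F1), at $E=K^{\sigma-1}$ we get
\[
Y=\mathbf a(\tau)+O(K^{-2+C\sigma}\|\mathbf a\|),
\]
where $\mathbf a=(\mathbf a_1,\mathbf a_2)\ne0$ is again a combination of a fixed finite set of real powers.

\emph{Comparison.} By (F1), the right side of \eqref{Zout} is
\[
Z(\tau)+\gamma_*\tau^{-2}\log\tau+O(K^{-2\sigma}\gamma_*).
\]
Here $Z=O(1)$ is a Laurent polynomial of bounded degree, and $|\gamma_*|\asymp K^{-1-\sigma}$ because $\mu\ne0$. Put
\[
f=\mathbf a_2-Z\mathbf a_1-\gamma_*\tau^{-2}(\log\tau)\,\mathbf a_1 .
\]
Powers of $\tau$ and their products with $\log\tau$ are linearly independent. So
\[
\|f\|\gtrsim\|\mathbf a_2-Z\mathbf a_1\|+|\gamma_*|\|\mathbf a_1\|\gtrsim|\gamma_*|\|\mathbf a\|.
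\]
If $(k,\ell)$ is singular, then $|f(\tau)|\lesssim K^{-2\sigma}|\gamma_*|\|\mathbf a\|$. By (F2), $\tau$ lies in $O(1)$ intervals of length $O(K^{-\delta})$. Since $k=aK\tau+O(K^\sigma)$, the lemma follows.
\end{proof}

\subsection{Moderate angular momentum}

\begin{lemma}\label{moderate}
If $\ell_0$ is large, there are $O(K^{0.86})$ singular pairs with $K\le k\le2K$ and $\ell_0\le\ell\le K^{0.81}$.
\end{lemma}

\begin{proof}
We show that, for fixed $\ell$, the values $\beta=b_k^{-2}$ of singular pairs are $c_1\ell^{-5}$-separated, for a small constant $c_1$. They lie in an interval of length $O(K^{-4})$. So the total number is $\lesssim\sum_\ell(1+\ell^5K^{-4})\lesssim K^{0.86}$.

Suppose that $k\ne\tilde k$ are singular and $\Delta=|\beta-\tilde\beta|\le c_1\ell^{-5}$. Proposition~\ref{index}(a) gives $\Delta\gtrsim K^{-5}$. We work with the rescaled solutions $w,\tilde w$ and a common window, in which $n\asymp\ell$. Let $y,\tilde y$ be the null vectors, cut off to the window and normalized.

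The entries of $\cJ/\ell$ in the window are holomorphic functions of $(1/\ell,\ell h_n,z_n)$. By Lemma~\ref{inner}, the symbol converges as $\ell\to\infty$ to a symbol $p_0$, holomorphically in $\beta\ell^4$. The zero set of $p_0$ is $\{n/\ell=m_\kappa(E)\}$. By Lemma~\ref{band} we have $\partial_zm_\kappa<0$ at $z=0$, and $z\asymp\beta n^4$. So the derivative $p_1$ of $p_0$ in $\beta\ell^4$, taken at $0$, has no zero on this curve. Since $\beta\ell^4\to0$,
\[
\cJ-\tilde\cJ=(\beta-\tilde\beta)\,\ell^5\big(\operatorname{Op}(p_1)+o(1)\big)
\]
in operator norm on the window, as $\ell_0,K\to\infty$.

In particular $\|\cJ\tilde y\|\lesssim c_1$. By \eqref{factor} and the conjugation that follows it, $\tilde y=\pm y+O(c_1)$. Also by \eqref{factor}, $\operatorname{Op}(p_1)$ acts on $\hat y$ as multiplication by $p_1(\Xi_0(\kappa),\kappa)$, up to $o(1)$. For small $c_1$ it follows that
\begin{equation}\label{lower}
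|\langle(\cJ-\tilde\cJ)y,\tilde y\rangle|\gtrsim\ell^5\Delta .
\end{equation}

On the other hand, the discrete Green formula reduces this pairing to terms at the two ends of the window. By Lemma~\ref{inner} and Cauchy's estimates, $c_n$ and $B_n$ there differ from $\tilde c_n$ and $\tilde B_n$ by $O(\ell^C\Delta)$. So by Lemma~\ref{local}, these terms are the Wronskians of $\varphi$ and $\tilde\varphi$ at the two ends, up to $O(\ell^Ce^{-c\ell}\Delta)$. The Wronskians are the integrals of $(V-\tilde V)\varphi\tilde\varphi$ over the two regions outside the window.

On $I_n$ we have $|V-\tilde V|\lesssim n^C\Delta$. For $n\le K^{0.9}$ this follows from Lemma~\ref{inner}. For larger $n$ it is trivial, since $\Delta\gtrsim K^{-5}$.

Outside the window, $\|\varphi\|_{L^2(I_n)}^2\lesssim n^C|B_n(y)|$. This follows from the margins in the proof of Lemma~\ref{local} and the Dirichlet coercivity on $I_n$. On the inner side, $\sum B_n(y)=O(e^{-c\ell})$.

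On the outer side, for $n\le K^{0.9}$, rescale $I_n$ to unit length. Then $\nu/r^2\asymp(\ell/n)^2$, so the Dirichlet form is $\gtrsim(\ell/n)^2\|\varphi\|_{H^1}^2$. The eigenvalues of the boundary form thus lie between $-C(n/\ell)^2$ and $-c$. Hence $\cond B_n\lesssim(n/\ell)^2$, and \eqref{agmon} gives
\[
S_n\le(1-c\ell/n)S_{n-1}.
\]
Beyond $K^{0.9}$ the sequence $S_n$ still decreases, and $n\le3K^{0.9\cdot(10/9)}$ is polynomially bounded in $K^{0.9}$. So for any prescribed $M$, if $\ell_0$ is large,
\[
\|\varphi\|_{L^2(I_n)}\lesssim e^{-c\ell}n^{-M}
\]
on the whole outer side. The same holds for $\tilde\varphi$, and in particular $\|\tilde\varphi\|_{L^2}\lesssim\ell^C$.

Both Wronskians are therefore $O(\ell^Ce^{-c\ell}\Delta)$. This contradicts \eqref{lower}.
\end{proof}

\subsection{The largest angular momenta}\label{largest}

\begin{lemma}\label{large}
At most $O(K^{1-\delta})$ values $k\in[K,2K]$ belong to a singular pair with $\ell>R_k\sqrt{\Lambda(K^{2\sigma-1})}$.
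\end{lemma}

\begin{proof}
Here we use the values $\varphi(c^{(m)})$ as coordinates. By the proof of Lemma~\ref{local} and monotonicity in $\nu$, the forms are positive definite from some outside index $m_0\asymp K^{2\sigma}$ inwards. Near $m_0$ their eigenvalues are $\gtrsim K^{2\sigma-1}$. At the last $m_0$ peaks we have $\nu/r^2\ge3-K^{3\sigma-1}$.

Suppose first that $|\nu/r^2-3|\lesssim K^{3\sigma-1}$ there. The function $\sech^2t$ solves $-\varphi''+(4-6\sech^2t)\varphi=0$. Centre it at $c^{(m)}$, and cut it off near the adjacent peaks. By \eqref{bump}, it solves \eqref{lin} with an $L^2$ error $O(K^{-1+4\sigma})$. The form is uniformly coercive on functions vanishing at these peaks. So these trial functions give the matrix entries up to $O(K^{-2+8\sigma})$.

The off-diagonal entries are therefore $O(K^{-3/2})$. By \eqref{bump}, the $m$-th diagonal entry is
\begin{equation}\label{diag}
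\frac43\Big(\frac{\nu}{(c^{(m)})^2}-3\Big)+\frac{a_3m+a_4}{c^{(m)}}+O(K^{-3/2}),
\end{equation}
with absolute constants $a_3,a_4$. Eliminating the inner variables adds a positive number to the diagonal entry at $m_0$, which is already $\gtrsim K^{2\sigma-1}$. If $\nu/r^2-3\ge K^{3\sigma-1}$, the matrix is positive definite, and it remains so for all larger $\nu$. Otherwise, by Gershgorin's theorem, singularity forces \eqref{diag} to be $O(K^{-3/2})$ for some $m<m_0$. That is,
\[
\ell=\sqrt3\,c^{(m)}+\mathrm{const}+O(K^{-1/2}).
\]
Here and below, constants may depend on $m$ and $K$, but not on $k$.

Put $\Delta=K^{-1/101}$. By \eqref{traj}, \eqref{ladder} and the expansion of $J$,
\[
\rho^{(n_1)}=\tfrac{\sqrt3}2R_k-n_1\log R_k+\mathrm{const}+O(\Delta).
\]
By Lemma~\ref{outer},
\[
c^{(m)}-\rho^{(n_1)}=(n_1-m+\tfrac12)\log R_k+\mathrm{const}+O(\Delta).
\]
With Proposition~\ref{index}(a), we obtain
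\[
\ell=\frac{3k}{2a}-\sqrt3\,(m-\tfrac12)\log k+\mathrm{const}+O(\Delta).
\]

Fix $m$, and cut $[K,2K]$ into intervals of length $L=K\Delta^{1/4}$. Over each interval the points $(k,\ell)$ lie in a convex set of area $O(Lm\Delta^{1/2})$. If they are not collinear, triangulation bounds their number by a constant times this area. If they are collinear, there are $O(K\Delta^{1/2})$ of them, because the curve has second derivative $\gtrsim K^{-2}$. So each $m$ contributes $O(Km\Delta^{1/2}+K\Delta^{1/4})$. Summing over $m\lesssim K^{2\sigma}$ proves the lemma, for small $\sigma$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proof}

\subsection{Outline of proof}
Lemmas~\ref{small}, \ref{moderate} and~\ref{large} leave the singular pairs with $\ell\ge K^{0.81}$ and $E_*\ge K^{2\sigma-1}$. For these, $E_*\lesssim K^{1.52}$. Put
\[
\Phi(\log R,\eta)=\big(\cK(R),\,j(R,E),\,R\sqrt{\Lambda(E)}\big).
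\]
Its real domain is covered by $O(\log K)$ squares of side $\asymp1$. On a fixed complex neighbourhood of each, $\Phi$ is holomorphic and $O(K)$.

By Propositions~\ref{index} and~\ref{quant}, each remaining pair gives an integer point
\begin{equation}\label{good}
(k,j,\ell)=\Phi(\log R_k,\eta_*)+O(K^{-N})=R_k\big(a,\bar s(E_*),\sqrt{\Lambda(E_*)}\big)+O(K^\sigma).
\end{equation}
We choose one such point for each $k$ that has one, and call the chosen points \emph{exceptional}. We will show that few of them lie on any one line, and that most of them lie on few lines.

At fixed $\ell$, the derivative $\partial_\eta j$ is comparable to
\[
W=\ell\,\partial_\eta m\asymp\ell\omega/q\gtrsim K^{2\sigma}.
\]
Indeed, $W\asymp\ell^5K^{-4}\ge K^{0.05}$ for $E\ge1$, and $W\asymp KE\log(2/E)$ for $E\le1$.

\subsection{The surface along a ray}

\begin{lemma}\label{ray}
Fix $0<\delta\le\sigma$ and an exceptional point $(k_1,j_1,\ell_1)$ with parameters $R_1,\eta_1$. Consider a line $j=m_0\ell+j_0$ through $(j_1,\ell_1)$ with $|j_0|\lesssim K^{-\delta}W$. Above this line, for $\eta$ near $\eta_1$, the surface $\Phi$ is the curve
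\[
k=A(\tau)+\frac{L(\tau)}{6\sqrt3\,R_1\tau},\qquad\tau=\ell/\ell_1 .
\]
Here $A$ is a Laurent polynomial of degree $O(1/\delta)$, independently of $N$. The function $L$ is holomorphic and $O(K^C)$ near the real range of $\tau$. On that range, $L=\log\tau+O(K^{-\delta/2})$.
\end{lemma}

\begin{proof}
Put $R=\ell/\sqrt{\Lambda(E)}$. The equation $j^\flat(R,E)=m_0\ell+j_0$ takes the form
\[
m(E)=m(E_1)+O\big(K^{-\delta}W(\ell_1^{-1}+|\ell|^{-1})\big).
\]
On the annulus $K^{-\delta/3}<|\tau|<K^{\delta/3}$, Rouch\'e's theorem gives a unique solution $\eta=\eta_1+O(K^{-2\delta/3})$. So $R(\tau)=R_1\tau(1+O(K^{-2\delta/3}))$ is single valued and holomorphic there.

Near real $\tau$, replacing $j^\flat$ by $j$ changes $R$ by $O(K^{-2})$. Now apply Proposition~\ref{index}(c). By (F1), $\cK^\flat(R(\tau))$ is within $O(K^{-2})$ of a Laurent polynomial of degree $O(1/\delta)$. Finally,
\[
\frac{\log R}{R}=\frac{\log R_1+\log\tau}{R_1\tau}+O(K^{-1-\delta/2}).\qedhere
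\]
\end{proof}

\subsection{Points on a line}

\begin{lemma}\label{line}
There is $\delta_0>0$, independent of $N$, such that every line contains $O(K^{1-\delta_0})$ exceptional points.
\end{lemma}

\begin{proof}
The line lies in a plane through the origin, with unit normal $\mathbf n$. By \eqref{good}, the function $f(\eta)=\mathbf n\cdot(a,\bar s,\sqrt\Lambda)$ is $O(K^{\sigma-1})$ at the parameters of its exceptional points.

As $E\to\infty$, the span of $a,\bar s,\sqrt\Lambda$ has a basis asymptotic to $1,E^{-1/8},E^{-5/8}$, by \eqref{sbar} and Lemma~\ref{band}. As $E\to0$, it has a basis $1,E,E\log E$, up to errors $O(E^2\log^2E)$. These expansions hold in the strip. In particular the three functions are linearly independent.

So on each unit interval of our range of $\eta$ we have $\sup|f|\gtrsim K^{2\sigma-1}/\log K$. The supremum on a complex neighbourhood is comparable. By (F2), the parameters $\eta_*$ lie in $O(\log K)$ intervals of length $K^{-2\delta_1}$, for some $0<\delta_1\le\sigma/2$.

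Fix one of these intervals. If the corresponding values of $k$ lie within $K^{1-\delta_1}$ of each other, there is nothing to prove. Otherwise \eqref{good} gives two points with
\[
|\ell_2/\ell_1-1|\gtrsim K^{-\delta_1},\qquad |j_2/\ell_2-j_1/\ell_1|\lesssim K^{-2\delta_1}W/\ell_1 .
\]
Hence the projection of the line to the $(j,\ell)$-plane satisfies the hypothesis of Lemma~\ref{ray} with $\delta=\delta_1$.

On the line, $k$ is an affine function of $\tau$ with slope $O(K)$. So the exceptional points satisfy
\[
\tilde A(\tau)+\tau^{-1}\log\tau=O(K^{-\delta_1/2}),
\]
where $\tilde A$ is a Laurent polynomial of degree $O(1/\delta_1)$. By linear independence, the left side has supremum $\gtrsim1$. By (F2), $\tau$ lies in $O(1)$ intervals of length $O(K^{-\delta_2})$, and the lemma follows.
\end{proof}

\subsection{Points on the surface}

\begin{lemma}\label{count}
There are $O(K^{1-\delta_0/8})$ exceptional points.
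\end{lemma}

\begin{proof}
Put $\epsilon=\delta_0/20$, and cut the parameter domain into $O(K^{2\epsilon}\log K)$ squares of side $K^{-\epsilon}$. It suffices to show that each square carries $O(K^{1-\delta_0/4})$ exceptional points.

\emph{An auxiliary polynomial.} There are $M=\binom{d+3}3$ monomials of degree at most $d$ in three variables. Evaluate them at $M$ points of the image of the square under $\Phi$. Taylor expansion in the two parameters shows that the determinant is
\[
O(K^{dM-c\epsilon M^{3/2}}).
\]
This tends to zero if $d=d(\epsilon)$ is large, since $M^{1/2}\asymp d^{3/2}$.

Passing to exceptional points changes the determinant by $O(K^{dM-N})$ and makes it an integer. So it vanishes. Hence a nonzero integer polynomial $P$, of degree at most $d$ and height $O(K^{dM})$, vanishes at all exceptional points of the square.

Put $\Psi=P\circ\Phi$. Its derivatives are $O(K^{C_1})$, with $C_1=C_1(d)$. At the parameters of exceptional points it is $O(K^{C_1-N})$.

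\emph{A derivative that is not small.} Fix an exceptional point $(k_1,j_1,\ell_1)$. Suppose first that $P(k,j_1\tau,\ell_1\tau)$ is not the zero polynomial. Apply Lemma~\ref{ray} with $j_0=0$ and $\delta=\sigma$, and put
\[
\tilde P(\tau,Y)=P\Big(A(\tau)+\frac{Y}{6\sqrt3R_1\tau},\,j_1\tau,\,\ell_1\tau\Big).
\]
This is a Laurent polynomial in $\tau$ and a polynomial in $Y$, of degree bounded in terms of $d$ and $\sigma$. Its leading coefficient in $Y$ has norm $\gtrsim K^{-d}$, because $P,j_1,\ell_1$ are integral.

The logarithm is transcendental. So there is $i_0=i_0(d,\sigma)$ such that the map sending $\tilde P$ to the $i_0$-jet of $\tilde P(\tau,\log\tau)$ at $\tau=1$ is injective. Approximate $L-\log\tau$ near $1$ by its Taylor polynomial of degree $C\log K$. Markov's inequality then shows that the $i_0$-jet of $L-\log\tau$ is $o(1)$. Hence some derivative of $\tilde P(\tau,L(\tau))$ of order at most $i_0$ is $\gtrsim K^{-d}$ at $\tau=1$.

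By the chain rule, some derivative of $\Psi$ of order at most $i_0$ is $\gtrsim K^{-d}$ at the parameter of our point. Note that $i_0$ does not depend on $N$.

If instead $P$ vanishes on the plane $\ell_1j=j_1\ell$, we replace $P$ by $\ell_1j-j_1\ell$. The new $\Psi$ has gradient $\gtrsim1$ at the parameter of our point. There are at most $d$ such planes.

\emph{Reduction to curves.} Set $N_{i_0}=d+1$ and $N_i=2N_{i+1}+C_1+20$, and take $N>N_0+C_1+1$. At each exceptional parameter there is a multi-index $\alpha$, of length $i<i_0$, with
\[
|\partial^\alpha\Psi|\le K^{-N_i},\qquad|\nabla\partial^\alpha\Psi|\ge K^{-N_{i+1}}.
\]
On the doubled square, replace $\Psi$ and $\Phi$ by Taylor polynomials $\tilde\Psi,\tilde\Phi$ of bounded degree, with errors $O(K^{-N})$ in $C^{i_0+1}$. The nonzero polynomial $\partial^\alpha\tilde\Psi$ vanishes within $O(K^{-20})$ of the parameter. So all exceptional points lie within $O(K^{-19})$ of a semialgebraic subset of $\R^3$ of dimension at most one and bounded complexity.

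By cell decomposition \cite{BCR}, this set is a union of $O(1)$ pieces. Each piece either has constant $k$, or is a graph over $k$ whose two components are monotone and convex or concave. A piece of the first kind is close to at most one exceptional point.

\emph{Reduction to lines.} Order the exceptional points near one graph by $k$. Consider the slopes $\Delta j/\Delta k$ and $\Delta\ell/\Delta k$ of consecutive differences. They are within $O(K^{-17})$ of slopes of chords of the graph, and distinct values differ by at least $cK^{-2}$. So both sequences of slopes are monotone. Each coordinate is also monotone, so the differences have total length $O(K)$.

At most $O(K^{1-\delta_0/4})$ differences are longer than $K^{\delta_0/4}$. The others have $O(K^{3\delta_0/4})$ possible directions. By monotonicity of the slopes, each direction occurs along a single line. By Lemma~\ref{line}, these lines contain $O(K^{3\delta_0/4}K^{1-\delta_0})$ exceptional points in total.
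\end{proof}

\subsection{Conclusion}
Choose $\ell_0$ as in Lemmas~\ref{local} and~\ref{moderate}. Then choose $\sigma$ so small that Lemma~\ref{large} holds and Lemma~\ref{small} holds for all $\ell<\ell_0$ with $\ell\ne1$. Lemmas~\ref{small}, \ref{moderate}, \ref{large} and~\ref{count} show that $O(K^{1-\delta})$ of the states with $K\le k\le2K$ are degenerate. Summing over dyadic ranges proves (i).

For (ii), let $u_k$ be nondegenerate, and let $v$ be a solution close to it in $H^1$. By the implicit function theorem, we can translate $v$ so that $f=v-u_k$ is small and orthogonal to $\ker H_k$. The operator $H_k:H^1\to H^{-1}$ is Fredholm, and $H_kf=3u_kf^2+f^3$. Hence
\[
\|f\|_{H^1}\lesssim\|f\|_{H^1}^2+\|f\|_{H^1}^3 ,
\]
which forces $f=0$. \qed

\end{document}
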